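\documentclass[12pt]{amsart}
\usepackage{a4wide,amsmath,amssymb}
\allowdisplaybreaks

\let\pa\partial
\let\na\nabla
\let\eps\varepsilon
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\diver}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}
\title[Two chemotaxis-consumption models]{Global classical solutions to two
chemotaxis-consumption models for large data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Two cross-diffusion models for bacteria that swim towards the oxygen they consume
are analyzed in smooth bounded domains: the fluid-free chemotaxis-consumption system
in any space dimension and the three-dimensional chemotaxis-Stokes system.
For both models, a unique global classical solution is shown to exist without any
smallness condition. It is bounded and tends to the homogeneous state.
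The sensitivity may be a matrix with a positive definite symmetric part and a
rotational part of arbitrary size, subject to a compatibility condition on the boundary.
The proof combines a scalar equation with nonnegative source for the oxygen deficit
and a local entropy inequality in which the antisymmetric terms cancel.
\end{abstract}

\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Introduction}

Aerobic bacteria move towards regions rich in oxygen and, in doing so, use up the
substance that attracts them. In a drop of water they form dense layers and plumes,
whose weight sets the fluid in motion \cite{Tuv05}. Cells close to a wall swim along
curved paths, so their mean flux need not be parallel to the oxygen gradient
\cite{XuOt09}.

The continuum description of this process goes back to Keller and Segel
\cite{KeSe71}. The cell density $n$ and the oxygen concentration $c$ solve
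\begin{align}
  \pa_t n + u\cdot\na n &= \diver(\na n - nS\na c), \label{eq.n} \\
  \pa_t c + u\cdot\na c &= \kappa\Delta c - nf(c), \label{eq.c}
\end{align}
where $S$ is the sensitivity matrix, $f$ the consumption rate, and $u$ the fluid velocity.
In the first model considered here, the fluid is at rest. Its simplest instance is
\begin{equation}\label{proto}
  \pa_t n = \Delta n - \chi\diver(n\na c), \quad \pa_t c = \Delta c - nc, \quad \chi>0.
\end{equation}
In the second model, the space dimension is $d=3$ and $u$ solves the Stokes equations
with a buoyancy force.

Whether solutions to these models can blow up for $d\ge 3$ is a central
question in the analysis of chemotaxis; see the survey \cite{LaWi23}.
Tao \cite{Tao11} obtained global classical solutions to \eqref{proto} when
$\chi\|c(0)\|_{L^\infty}$ is small, and the admissible range was enlarged in
\cite{BaKh17}. For large data, the known results rest on an entropy functional
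\cite{DLM10,Win12}. It gives classical solutions for $d=2$. For $d=3$, it gives weak
solutions to both models \cite{TaWi12,Win12}, which in the fluid-free case become
smooth after a waiting time \cite{TaWi12}. Blow-up criteria can be found in
\cite{JWZ18}, and weak solutions obeying a local entropy inequality are constructed in
\cite{CLWW23}. For general matrix-valued sensitivities, there are classical solutions for small
data \cite{CaLa16,LSWX15} and generalized solutions for large data \cite{Win15}.
To the best of our knowledge, the global classical solvability for large data has
remained open in every dimension $d\ge 3$, even for \eqref{proto}.

We prove that blow-up does not occur. Both models have a unique global classical
solution for arbitrarily large initial data (Theorem \ref{thm.ex}). This solution is
bounded uniformly in time and converges to the homogeneous state
(Theorem \ref{thm.long}). The domain need not be convex, the diffusivity $\kappa>0$ is
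arbitrary, and $f$ is increasing and concave. The matrix $S(x)$ may be
anisotropic and may have a rotational part of any size. We require that its symmetric part be
positive definite and that, on the boundary, the normal be an eigenvector of $S$ and
$S^\top$. Matrices without these two properties are not covered.

Both theorems follow from an a priori estimate for \eqref{eq.n}-\eqref{eq.c} that holds
for any incompressible velocity in the space-time Lebesgue space $L^{d+2}$
(Theorem \ref{thm.main}). In particular, if $u$ solves the three-dimensional Navier-Stokes
equations, the $L^p$ norms of $n$ ($p<\infty$) stay bounded as long as $u$ alone satisfies
Serrin's $L^5$ condition. We do not verify this condition in the Navier-Stokes case.

One ingredient of our approach, a scalar equation with nonnegative source,
loosely follows an idea of Zamponi and J\"ungel \cite{ZaJu13} from spin
transport in graphene. They control a strongly coupled system for a charge density
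$n_0$ and a spin vector $\vec n$ through the single function $1-|\vec n|^2/n_0^2$.
The antisymmetric cross-diffusion terms drop out of its equation, the remaining source
is a nonnegative quadratic expression, and Stampacchia truncation applies.
A similar function here is the oxygen deficit $W=1-c^2/M^2$, where $M$ is the initial
maximum of $c$. It solves
\begin{equation}\label{eq.W}
  \pa_t W + u\cdot\na W - \kappa\Delta W = 2G, \quad
  G = M^{-2}\big(\kappa|\na c|^2 + ncf(c)\big)\ge 0.
\end{equation}
In our setting, both this identity and the bound $W\ge 0$ are elementary. The gain comes
from using the truncation locally and from keeping the source. Near any
point at a possible blow-up time, $W$ converges in the mean to its lower limit,
and the rescaled source tends to zero, except possibly in a thin final time layer.

The main obstacle is that $G$ does not see cells located where the oxygen is
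exhausted. We deal with them by a local entropy inequality, in which the antisymmetric
part of $S$ cancels to leading order. It implies a reverse H\"older inequality for
$n+|\na c|^2/f(c)$ that is linear and needs no smallness of this function.
Hence sets of small measure carry only a small fraction of the cells. Together
with a decay lemma, this shows that $c$ is continuous up to the possible blow-up time.
A variant of the weighted functional of \cite{Tao11} then bounds $n$ in every $L^p$, $p<\infty$.

The use of a scalar subsolution to exclude singular points is classical for
systems with diagonal principal part \cite{Caf82,GiSt81}. Local entropy inequalities
were used for the partial regularity of cross-diffusion systems in \cite{BRZ22}.
Recently, Bothe \cite{Bot26} obtained large-data strong solutions to a class of Maxwell-Stefan
systems by De Giorgi estimates for suitable scalar variables.

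Section \ref{sec.model} introduces the two models and their scaling.
The a priori estimate is proved in Section \ref{sec.given}, and
Section \ref{sec.two} contains the results on global existence and long-time behavior.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Models and scaling}\label{sec.model}

\subsection{The two models}

Let $\Omega\subset\R^d$ ($d\ge 2$) be a bounded domain with smooth boundary and
exterior unit normal $\nu$, and let $\kappa>0$. We split
$S\in C^\infty(\overline\Omega;\R^{d\times d})$ as $S=B+A$ with $B=B^\top$ and $A=-A^\top$.
Throughout the paper, we assume that
\begin{align}
  & f\in C^\infty([0,\infty)), \quad f(0)=0, \quad f'>0, \quad f''\le 0, \label{hyp.f} \\
  & B\mbox{ is positive definite in }\overline\Omega, \qquad
  A\nu=0\ \mbox{ and }\ B\nu\parallel\nu\ \mbox{ on }\pa\Omega. \label{hyp.S}
\end{align}
Examples are $f(c)=c$ and $f(c)=c/(1+c)$, as well as $S=\chi I$ with $\chi>0$. For $d=3$, one may also take
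$S\xi=\chi\xi+b(x)\wedge\xi$, where the smooth field $b$ is normal to the wall on
$\pa\Omega$ and arbitrary in $\Omega$.

The boundary and initial conditions are
\begin{equation}\label{bic}
  \na n\cdot\nu = \na c\cdot\nu = 0,\ \ u=0\quad\mbox{on }\pa\Omega, \qquad
  (n,c,u)(0)=(n_I,c_I,u_I)\quad\mbox{in }\Omega.
\end{equation}
By \eqref{hyp.S}, both $B\na c$ and $A\na c$ are tangential to $\pa\Omega$, so
\eqref{bic} is the usual no-flux condition.
The \emph{first model} consists of \eqref{eq.n}, \eqref{eq.c}, and \eqref{bic} with $u=0$.
In the \emph{second model}, $d=3$ and
\begin{equation}\label{eq.u}
  \pa_t u - \Delta u + \na P = n\na\Phi, \quad \diver u=0,
\end{equation}
where $\Phi\in C^\infty(\overline\Omega)$ is a given potential.

We call $(n,c,u)$ a \emph{regular solution on} $[0,T)$ if these functions are smooth in
$\overline\Omega\times[0,T)$, $n>0$, $c>0$, $\diver u=0$, and \eqref{eq.n}, \eqref{eq.c}
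and the boundary conditions in \eqref{bic} hold. No evolution equation for $u$ is required.
The mass $\int_\Omega n\,dx$ of such a solution is constant, and
$c\le M:=\max c(\cdot,0)$ by the maximum principle. On $[0,M]$, the functions
$f'(c)$ and $f(c)/c$ lie between positive constants. We set
$$
  w = \frac{\na c}{f(c)}, \quad H=\na w, \quad \Gamma = f(c)|w|^2 = \frac{|\na c|^2}{f(c)},
  \quad q = 1+\frac2d, \quad \Omega_T=\Omega\times(0,T).
$$
Since $w$ is a gradient, the matrix $H$ is symmetric. Moreover, $|\na c|^2\le f(M)\Gamma$.
The identity
$$
  \frac{d}{dt}\int_\Omega\Big(c\log\frac{c}{M}-c\Big)dx
  + \kappa\int_\Omega\frac{|\na c|^2}{c}dx = \int_\Omega nf(c)\log\frac{M}{c}\,dx
$$
has a right-hand side that is bounded by a multiple of the mass. Therefore,
\begin{equation}\label{L1}
  n+\Gamma\in L^1(\Omega_T)\quad\mbox{if }T<\infty.
\end{equation}

\subsection{Parabolic scaling}\label{sec.scale}

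For $z_0=(x_0,t_0)$ with $x_0\in\overline\Omega$ and $r^2\le t_0\le T<\infty$, let
$$
  U_r(x_0)=\{x\in\Omega:|x-x_0|<r\}, \quad Q_r(z_0)=U_r(x_0)\times(t_0-r^2,t_0).
$$
The scaled energy and the mean concentration are
$$
  E(z_0,r) = \frac{1}{r^{d}}\int_{Q_r(z_0)}(n+\Gamma)dxdt, \quad
  \bar c(z_0,r) = \frac{1}{|Q_r(z_0)|}\int_{Q_r(z_0)}c\,dxdt.
$$
By \emph{rescaling $Q_r(z_0)$ to $Q_1$}, we mean replacing $(n,c,u)$ by
$(r^2n,c,ru)(x_0+rx,t_0+r^2t)$, $S$ by $S(x_0+rx)$, and $\Omega$ by $(\Omega-x_0)/r$.
We keep the same symbols, and $U_\rho$, $Q_\rho$ are then centered at the origin.
Equations \eqref{eq.n}, \eqref{eq.c}, and \eqref{eq.W}, the bound $M$, and the space-time
$L^{d+2}$ norm of $u$ are invariant, and $E(z_0,r)$ becomes $\int_{Q_1}(n+\Gamma)dxdt$.

We use the following standard facts.

\smallskip
(F1) The Gagliardo-Nirenberg inequality
$\|\psi\|_{L^{2q}(\Omega)}^{2q}\le C\|\psi\|_{L^2(\Omega)}^{4/d}\|\psi\|_{H^1(\Omega)}^2$
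holds. It implies, for any time interval $J$,
$$
  \|\psi\|_{L^{2q}(\Omega\times J)}^2 \le C\sup_{J}\|\psi\|_{L^2(\Omega)}^2
  + C\int_J\|\psi\|_{H^1(\Omega)}^2dt.
$$

(F2) The trace inequality
$\int_{\pa\Omega}\psi^2ds\le C\int_\Omega(|\psi||\na\psi|+\psi^2)dx$ holds.

\smallskip
(F3) There is $r_0\in(0,1]$ such that $U_r(x_0)$ is star-shaped with respect to a ball of
radius $r/8$ for all $x_0\in\overline\Omega$ and $r\le r_0$. Thus
$|U_r(x_0)|\ge r^d/C$, and the $L^1$ Poincar\'e inequality holds in $U_r(x_0)$ with constant $Cr$.

\smallskip
(F4) For $\lambda\in\{1,\kappa\}$, the Neumann heat kernel $N_\lambda(x,y,t)$ of
$\pa_t-\lambda\Delta$ has unit mass and satisfies, for $0<t\le 1$ and $j,k\in\{0,1\}$,
$$
  |\na_x^j\na_y^kN_\lambda| \le Ct^{-(d+j+k)/2}e^{-|x-y|^2/(Ct)}, \quad
  N_\lambda \ge C^{-1}t^{-d/2}e^{-C|x-y|^2/t};
$$
see \cite{EiIv70,GySa11}. The bound for the mixed derivative follows from the other
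upper bounds and the semigroup property.

\smallskip
From now on, all radii are at most $r_0$. Facts (F1)-(F4) hold in every
rescaled domain with the same constants, because the lower-order terms only gain powers of
$r\le 1$. Rescaling also does not increase the curvature of $\pa\Omega$ or the $C^2$ norm of $S$.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Analysis for a given velocity field}\label{sec.given}

The goal of this section is the following a priori estimate.

\begin{theorem}\label{thm.main}
Assume \eqref{hyp.f}-\eqref{hyp.S}, let $T<\infty$, and let $(n,c,u)$ be a regular solution
on $[0,T)$ such that $u\in L^{d+2}(\Omega_T)$. Then $c$ extends continuously to
$\overline\Omega\times[0,T]$, and $n\in L^\infty(0,T;L^p(\Omega))$ for all $p<\infty$.
\end{theorem}

The proof is given at the end of the section, after several lemmas.
Unless stated otherwise, constants $C$ depend only on $\Omega$, $\kappa$, $f$, $S$, and $M$.
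In particular, they are the same for all rescaled solutions. We write $f$, $f'$, $f''$ for
$f(c)$, $f'(c)$, $f''(c)$.

\subsection{Entropy dissipation}

For $m>0$, we define
\begin{align*}
  & h_m = n\log\frac nm - n + m\ge 0, \qquad g = \frac f2\,w\cdot Bw, \qquad
  K_m = m + n\Big(\log\frac nm\Big)^2, \\
  & \D = \frac{|\na n|^2}{n} + n\Gamma + f|H|^2 + f|w|^4 .
\end{align*}
Since $\na f=f'fw$, these functions satisfy
\begin{equation}\label{elem}
\begin{aligned}
  & n+h_m\le CK_m, \quad n\le h_m+2m, \quad \Gamma/C\le g\le C\Gamma, \\
  & |\na\sqrt n|^2 + |\na\sqrt\Gamma|^2 + \Gamma^2 \le C\D.
\end{aligned}
\end{equation}
For a smooth cutoff function $0\le\zeta\le 1$, we set
$Z=\zeta^2+|\na\zeta|^2+\zeta|\pa_t\zeta|$. No boundary condition is imposed on $\zeta$.

\begin{lemma}\label{lem.ent}
There are $\gamma>0$ and $C>0$, independent of $m$ and $\zeta$, such that every
regular solution, rescaled or not, satisfies
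\begin{equation}\label{ent}
  \frac{d}{dt}\int_\Omega\zeta^2(h_m+g)dx + \gamma\int_\Omega\zeta^2\D\,dx
  \le C\int_\Omega\big(Z(K_m+\Gamma) + \zeta|\na\zeta||u|K_m\big)dx + I,
\end{equation}
where
\begin{equation}\label{I1}
  |I| \le C\int_\Omega|u|\,\zeta\sqrt\Gamma\,\big(\zeta\sqrt\D+\sqrt{Z\Gamma}\big)dx.
\end{equation}
If $\zeta\equiv 1$, then also $|I|\le C\int_\Omega(|u|+|\na u|)\Gamma\,dx$.
\end{lemma}

\begin{proof}
All error terms not containing $u$ will be bounded by a multiple of
$$
  \mathcal R = \int_\Omega\Big(Z(K_m+\Gamma) + \zeta\sqrt{Z(K_m+\Gamma)\D}\Big)dx.
$$

{\em Step 1: The oxygen part.} Dividing \eqref{eq.c} by $f$ and taking the gradient gives
$$
  \pa_t w = \kappa\big(\Delta w + 2f'Hw + ff''|w|^2w\big) - \na(n+u\cdot w).
$$
Furthermore, $\pa_tg=(f'\pa_tc/f)g+fBw\cdot\pa_tw$ and
$$
  \Delta g = \Big(\frac{f'\Delta c}{f}+ff''|w|^2\Big)g + 2ff'Hw\cdot Bw + fBw\cdot\Delta w
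  + f\tr(HBH) + R,
$$
where $R$ collects the terms with derivatives of $B$. Consequently,
\begin{equation}\label{eq.g}
\begin{aligned}
  \pa_tg-\kappa\Delta g &= -\kappa f\tr(HBH) - f'ng + \kappa ff''|w|^2g
  - B\na c\cdot\na n - \kappa R \\
  &\phantom{xx}{}- f'(u\cdot w)g - B\na c\cdot\na(u\cdot w).
\end{aligned}
\end{equation}
The term containing $f''$ is nonpositive, and
$$
  |R|+|\na g| \le Cf\big(|w|^2+|w|^3+|w||H|\big) \le C\big(\Gamma+\sqrt{\Gamma\D}\big).
$$
On $\pa\Omega$, we have $w\cdot\nu=0$, and $Bw$ is tangential. Differentiating
$w\cdot\nu=0$ in the direction $Bw$ yields $|\nu\cdot HBw|\le C|w|^2$. Hence
$|\na g\cdot\nu|\le C\Gamma$ on $\pa\Omega$. By (F2) with $\psi=\zeta\sqrt\Gamma$ and \eqref{elem},
$\int_{\pa\Omega}\zeta^2\Gamma\,ds\le C\mathcal R$. We multiply \eqref{eq.g} by $\zeta^2$
and integrate:
\begin{equation}\label{ent.g}
  \frac{d}{dt}\int_\Omega\zeta^2g\,dx + \int_\Omega\zeta^2\big(\kappa f\tr(HBH)+f'ng\big)dx
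  \le -\int_\Omega\zeta^2B\na c\cdot\na n\,dx + C\mathcal R + I,
\end{equation}
where $I$ is the integral of $\zeta^2$ times the second line of \eqref{eq.g}.

Integration by parts gives
$I=\int_\Omega(u\cdot w)(\diver(\zeta^2B\na c)-\zeta^2f'g)dx$. Together with
$|\diver(B\na c)|+g\le Cf(|H|+|w|^2+|w|)$, this proves \eqref{I1}.
The second line of \eqref{eq.g} also differs from $-u\cdot\na g$ by at most
$C(|u|+|\na u|)\Gamma$. Since $\int_\Omega u\cdot\na g\,dx=0$, the bound for
$\zeta\equiv 1$ follows.

{\em Step 2: The cell part.} Testing \eqref{eq.n} with $\zeta^2\log(n/m)$, we obtain
\begin{align*}
  \frac{d}{dt}\int_\Omega\zeta^2h_m\,dx + \int_\Omega\zeta^2\frac{|\na n|^2}{n}dx
  &= \int_\Omega\zeta^2\na n\cdot(B+A)\na c\,dx
  + 2\int_\Omega\zeta h_m(\pa_t\zeta+u\cdot\na\zeta)dx \\
  &\phantom{xx}{}- 2\int_\Omega\zeta\log\frac nm\,(\na n-nS\na c)\cdot\na\zeta\,dx.
\end{align*}
The last integral is bounded by $C\mathcal R$, because $|\na n|+n|\na c|\le C\sqrt{n\D}$.
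The term with $B$ cancels the corresponding one in \eqref{ent.g}. In the term with $A$, the
second derivatives of $c$ drop out by antisymmetry, and no boundary integral appears:
$$
  \bigg|\int_\Omega\zeta^2\na n\cdot A\na c\,dx\bigg|
  = \bigg|\int_\Omega n\,\diver(\zeta^2A\na c)dx\bigg|
  \le C\int_\Omega\zeta(\zeta+|\na\zeta|)n|\na c|dx \le C\mathcal R.
$$

{\em Step 3: The quartic term.} We multiply the identity
$$
  \diver(f|w|^2w) = ff'|w|^4 + 2fw\cdot Hw + f|w|^2\tr H
$$
by $\zeta^2$, integrate by parts using $w\cdot\nu=0$, and apply Young's inequality. This gives
$$
  \int_\Omega\zeta^2f|w|^4dx \le C\int_\Omega\zeta^2f|H|^2dx + C\int_\Omega Z\Gamma\,dx.
$$
Since $B$ is positive definite, the dissipation terms in Steps 1 and 2 therefore
add up to at least $2\gamma\int_\Omega\zeta^2\D\,dx-C\mathcal R$ for some $\gamma>0$.
Young's inequality, applied to the square root in $\mathcal R$, yields \eqref{ent}.
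\end{proof}

We now choose for $m$ the scaled energy itself. It is essential that $m$ may be large
in the next lemma and that the estimate is linear in $m$.

\begin{lemma}\label{lem.RH}
There exists $\eta_0\in(0,1]$ with the following property. If $Q_r(z_0)$ is rescaled to
$Q_1$, $\|u\|_{L^{d+2}(Q_1)}\le\eta_0$, and $m=E(z_0,r)$, then
$$
  \|n+\Gamma\|_{L^q(Q_{1/2})} + \int_{Q_{1/2}}\D\,dxdt \le Cm.
$$
In particular, every measurable set $\Sigma\subset Q_{1/2}$ satisfies
\begin{equation}\label{small}
  \int_\Sigma(n+\Gamma)dxdt \le Cm|\Sigma|^{2/(d+2)}.
\end{equation}
\end{lemma}

\begin{proof}
If $t_0=T$, we remove a top layer of thickness $\eps$ from all cylinders and let
$\eps\to 0$ at the end. So we may assume that all quantities below are finite. Set
$$
  Y(\rho)=\|n+\Gamma\|_{L^q(Q_\rho)}+\int_{Q_\rho}\D\,dxdt.
$$
Let $1/2\le\rho<\rho'\le 1$ and $\Lambda=(\rho'-\rho)^{-1}$. Choose $\zeta$ such that
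$\zeta=1$ in $Q_\rho$, $\zeta=0$ for $|x|\ge\rho'$ or $t\le-(\rho')^2$, and $Z\le C\Lambda^2$.
Define
$$
  X = \sup_{-1<t<0}\int_\Omega\zeta^2(h_m+g)dx + \int_{Q_1}\zeta^2\D\,dxdt.
$$
By (F1), applied to $\zeta\sqrt n$ and $\zeta\sqrt\Gamma$, and by \eqref{elem},
\begin{equation}\label{XY}
  \|\zeta^2(n+\Gamma)\|_{L^q(Q_1)} \le C(X+\Lambda^2m).
\end{equation}
H\"older's inequality with exponents $d+2$, $2q$, and $2$, used in \eqref{I1}, then shows that
$\int_{-1}^0|I|dt\le C\eta_0(X+\Lambda^2m)$. We integrate \eqref{ent} in time and absorb this
term by taking $\eta_0$ small. With $q_1=(d+2)/(d+1)$, the exponent dual to $d+2$, we arrive at
$$
  X \le C\Lambda^2\big(m+\|K_m\|_{L^{q_1}(Q_{\rho'})}\big).
$$

Let $\sigma=1/(2(d+2))$. Then $K_m\le Cm(1+(n/m)^{1+\sigma})$ and
$$
  \frac{1}{q_1} = \Big(\frac14+\sigma\Big) + \frac{3}{4q}.
$$
Since $\|n/m\|_{L^1(Q_1)}\le 1$, H\"older's inequality gives
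$$
  \big\|(n/m)^{1+\sigma}\big\|_{L^{q_1}(Q_{\rho'})}
  \le \|n/m\|_{L^1(Q_{\rho'})}^{1/4+\sigma}\|n/m\|_{L^q(Q_{\rho'})}^{3/4}
  \le \big(Y(\rho')/m\big)^{3/4}.
$$
Combining these estimates with \eqref{XY}, we find that
$$
  Y(\rho) \le C\Lambda^2\big(m+m^{1/4}Y(\rho')^{3/4}\big)
  \le \frac12Y(\rho') + \frac{Cm}{(\rho'-\rho)^8}.
$$
The iteration lemma \cite[Chapter V, Lemma 3.1]{Gia83} implies that $Y(1/2)\le Cm$.
Estimate \eqref{small} follows from H\"older's inequality, as $1-1/q=2/(d+2)$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\subsection{The equation for the oxygen deficit}

The function $W=1-c^2/M^2$ takes values in $[0,1]$ and solves \eqref{eq.W} with
$\na W\cdot\nu=0$ on $\pa\Omega$. We begin with a local version of the truncation argument.

\begin{lemma}\label{lem.trunc}
Let $Q_r(z_0)$ be rescaled to $Q_1$ and let $\|u\|_{L^{d+2}(Q_1)}\le 1$. Then, for all $k\in\R$,
$$
  \sup_{Q_{1/2}}(k-W)^+ \le C\|(k-W)^+\|_{L^2(Q_1)}.
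$$
\end{lemma}

\begin{proof}
Let $\psi=(\ell-W)^+$ for some level $\ell$, and let $\zeta$ vanish for $|x|\ge 1$ or $t\le-1$.
We test \eqref{eq.W} with $-\psi\zeta^2$. Since $G\ge 0$,
$$
  \frac12\,\frac{d}{dt}\int_\Omega\psi^2\zeta^2dx + \kappa\int_\Omega|\na(\psi\zeta)|^2dx
  \le \int_\Omega\psi^2\big(\kappa|\na\zeta|^2+\zeta\pa_t\zeta+\zeta u\cdot\na\zeta\big)dx.
$$
The time integral of the drift term is at most
$\|\psi\zeta\|_{L^{2q}(Q_1)}\|\psi\na\zeta\|_{L^2(Q_1)}$. By (F1) and Young's inequality,
$\|\psi\zeta\|_{L^{2q}(Q_1)}^2\le C\int_{Q_1}Z\psi^2dxdt$.

For $b>0$, set $k_j=k-b(1-2^{-j})$, $\rho_j=(1+2^{-j})/2$, and
$y_j=\|(k_j-W)^+\|_{L^2(Q_{\rho_j})}^2$. We use the previous estimate with $\ell=k_{j+1}$
and a cutoff between $Q_{\rho_{j+1}}$ and $Q_{\rho_j}$. The H\"older and Chebyshev inequalities give
$$
  y_{j+1} \le C4^jy_j\,\big|\{W<k_{j+1}\}\cap Q_{\rho_j}\big|^{2/(d+2)}
  \le C4^jy_j\big(4^{j+1}b^{-2}y_j\big)^{2/(d+2)}.
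$$
Hence $y_j\to 0$ if $b^2\ge Cy_0$ with $C$ large enough
\cite[Chapter II, Lemma 5.6]{LSU68}. This means that $W\ge k-b$ in $Q_{1/2}$.
\end{proof}

In the rest of this subsection, the assumptions of Theorem \ref{thm.main} hold. We fix
$z_0=(x_0,T)$ with $x_0\in\overline\Omega$ and set
$$
  \omega(r)=\inf_{Q_r(z_0)}W, \quad \omega_0=\lim_{r\to 0}\omega(r), \quad
  a = M\sqrt{1-\omega_0} = \limsup_{z\to z_0}c(z).
$$
Observe that $\omega(r)\le\omega_0$.

\begin{lemma}\label{lem.W}
Let $0<\tau<1/2$ and let $Q_r(z_0)$ be rescaled to $Q_1$. Then, as $r\to 0$,
$$
  \int_{Q_1}|c-a|\,dxdt\to 0, \qquad \int_{Q_1\cap\{t<-2\tau^2\}}G\,dxdt\to 0.
$$
\end{lemma}

\begin{proof}
Fix $\eps>0$. The symbol $o(1)$ refers to the limit $r\to 0$ with $\tau$ and $\eps$ fixed.
Since the original velocity belongs to $L^{d+2}(\Omega_T)$, the rescaled one satisfies
$\|u\|_{L^{d+2}(\Omega\times(-1,0))}=o(1)$.

{\em Step 1: Choice of a point.} Let $k=\omega_0+\eps$ and $\Sigma=\{W<k\}\cap Q_\tau$.
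We have $\sup_{Q_{\tau/2}}(k-W)\ge\eps$, and $k-W\le 2\eps$ in $Q_1$ if $r$ is small.
Lemma \ref{lem.trunc}, applied at the scale $\tau r$, gives
$\eps\le 2C\eps(\tau^{-(d+2)}|\Sigma|)^{1/2}$. Therefore, $|\Sigma|\ge\tau^{d+2}/C$.

Next, consider
$$
  J(x,t) = \int_{-1}^t\int_\Omega|\na_yN_\kappa(x,y,t-s)|\,|u(y,s)|\,dyds.
$$
By (F4), the kernel is dominated by a convolution kernel in $L^1(\R^d\times(0,1))$.
Young's convolution inequality shows that $\|J\|_{L^{d+2}(Q_1)}=o(1)$.
So we can pick $(x,t)\in\Sigma$ with $J(x,t)=o(1)$.

{\em Step 2: Duhamel's formula.} Let $-1\le s\le-2\tau^2$. We write
$u\cdot\na W=\diver(uW)$ in \eqref{eq.W} and use $0\le W\le 1$ to obtain
$$
  \int_\Omega N_\kappa(x,y,t-s)W(y,s)dy
  + 2\int_s^t\int_\Omega N_\kappa(x,y,t-s')G(y,s')dyds' \le W(x,t)+J(x,t).
$$
The right-hand side is at most $\omega_0+\eps+o(1)$.
We subtract $\omega_*=\omega(\sqrt r)=\omega_0-o(1)$ from both sides. In the rescaled
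variables, $W(y,s)\ge\omega_*$ for $|y|<r^{-1/2}$, while the kernel has mass $o(1)$ outside
this ball. Moreover, by (F4), $N_\kappa\ge 1/C_\tau$ for $|x-y|\le 2$ and time differences in
$[\tau^2,1]$. It follows that, uniformly in $s$,
$$
  \int_{U_1}\big(W(y,s)-\omega_*\big)dy + \int_s^{-2\tau^2}\int_{U_1}G\,dyds'
  \le C_\tau\eps+o(1),
$$
and both integrands are nonnegative. Taking $s=-1$ and then $\eps\to 0$ proves the second
assertion. Integrating over $s$ instead, we get
$\limsup_{r\to 0}\int_{Q_1}|W-\omega_0|dxdt\le C_\tau\eps+C\tau^2$.
We let $\eps\to 0$ and then $\tau\to 0$. The first assertion follows from
$|c-a|^2\le M^2|W-\omega_0|$.
\end{proof}

\begin{lemma}\label{lem.zero}
If $a>0$, then $E(z_0,r)\to 0$ as $r\to 0$.
\end{lemma}

\begin{proof}
Rescale $Q_r(z_0)$ to $Q_1$ and let $\Sigma$ be the subset of $Q_{1/2}$ where $c<a/2$ or
$t\ge-2\tau^2$. By Lemma \ref{lem.W}, $|\Sigma|\le C\tau^2+o(1)$. In $Q_{1/2}\setminus\Sigma$, we
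have $n+\Gamma\le C_aG$, so the integral of $n+\Gamma$ over this set is $o(1)$, again by
Lemma \ref{lem.W}. On $\Sigma$, we apply \eqref{small}. Thus,
$$
  E(z_0,r/2) = 2^d\int_{Q_{1/2}}(n+\Gamma)dxdt
  \le C\big(\tau^2+o(1)\big)^{2/(d+2)}E(z_0,r) + o(1).
$$
For a sufficiently small fixed $\tau$, this becomes $E(z_0,r/2)\le\frac12E(z_0,r)+o(1)$.
Since $E(z_0,r)$ is finite by \eqref{L1}, it tends to zero along a dyadic sequence of radii.
The inequality $E(z_0,\rho)\le 2^dE(z_0,r)$ for $r/2\le\rho\le r$ covers the remaining radii.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\subsection{Decay of the scaled energy}

Once the scaled energy is small, it decays geometrically, provided that the mean
concentration stays away from zero.

\begin{lemma}\label{lem.decay}
For every $\delta\in(0,1]$, there exist $\theta\in(0,1/4)$, $\eps_1>0$, and $C_\delta>0$ with
the following property. If $z=(x,t)$ with $r^2\le t<T$ and
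$$
  E(z,r)\le\eps_1, \quad \|u\|_{L^{d+2}(Q_r(z))}\le\eps_1, \quad \bar c(z,r)\ge\delta,
$$
then
$$
  E(z,\theta r)\le\tfrac14E(z,r), \quad
  |\bar c(z,\theta r)-\bar c(z,r)|\le C_\delta E(z,r)^{1/2}.
$$
\end{lemma}

\begin{proof}
We rescale $Q_r(z)$ to $Q_1$, write $m=E(z,r)$ and $\bar c=\bar c(z,r)$, and suppose that
$\eps_1\le\eta_0$. Then $m\le 1$ and Lemma \ref{lem.RH} applies. As before, $\sigma=1/(2(d+2))$.

{\em Step 1: Size of the oscillation and of the flux.}
Let $\varphi$ be a smooth function of unit integral, supported in the ball from (F3).
By \eqref{eq.c},
$$
  \int_{-1}^0\bigg|\frac{d}{dt}\int_\Omega\varphi c\,dx\bigg|dt
  \le C\int_{Q_1}\big((1+|u|)|\na c|+n\big)dxdt \le C\sqrt m.
$$
Together with the Poincar\'e inequality on each time slice, this yields
\begin{equation}\label{poinc}
  \|c-\bar c\|_{L^1(Q_1)} \le C\sqrt m.
\end{equation}
The second assertion follows from \eqref{poinc} and (F3) once $\theta$ is fixed.

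The set $\Sigma_0=\{\Gamma>\sqrt m\}\cap Q_{1/2}$ has measure at most $\sqrt m$.
By Lemma \ref{lem.RH},
$$
  \int_{Q_{1/2}}n\sqrt\Gamma\,dxdt \le m^{5/4}
  + \bigg(\int_{Q_{1/2}}n\Gamma\,dxdt\bigg)^{1/2}\bigg(\int_{\Sigma_0}n\,dxdt\bigg)^{1/2}
  \le Cm^{1+\sigma}.
$$
The same lemma gives $\|nu\|_{L^1(Q_{1/2})}\le C\eps_1m$ and
$\|\na n\|_{L^1(Q_{1/2})}\le Cm$. In particular,
\begin{equation}\label{flux}
  \|n(S\na c+u)\|_{L^1(Q_{1/2})} \le C\eps_1^\sigma m.
\end{equation}

{\em Step 2: Comparison with the heat equation.}
Let $v$ solve $\pa_tv-\lambda\Delta v=b-\diver F$ with $\na v\cdot\nu=F\cdot\nu=0$ on
$\pa\Omega$, where $\lambda\in\{1,\kappa\}$. Let $\zeta=1$ in $Q_{3/8}$ and $\zeta=0$ for
$|x|\ge 1/2$ or $t\le-1/4$. Testing with $\zeta N_\lambda(x,\cdot,t-\cdot)$ shows that
$v=v_1+v_2$ in $Q_{1/4}$, where
\begin{align*}
  v_1(x,t) &= \int_{-1}^t\int_\Omega\Big(N_\lambda\big(v\pa_s\zeta+(F-\lambda\na v)\cdot\na\zeta\big)
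  + \lambda v\na_yN_\lambda\cdot\na\zeta\Big)dyds, \\
  v_2(x,t) &= \int_{-1}^t\int_\Omega\zeta\big(N_\lambda b+\na_yN_\lambda\cdot F\big)dyds.
\end{align*}
The derivatives of $\zeta$ are supported at a fixed parabolic distance from $Q_{1/4}$.
Hence, by (F4),
$$
  \sup_{Q_{1/4}}\big(|v_1|+|\na v_1|\big) \le C\int_{Q_{1/2}}\big(|v|+|\na v|+|F|\big)dxdt.
$$
Moreover, $\|v_2\|_{L^1(Q_{1/4})}\le C\|F\|_{L^1(Q_{1/2})}$ if $b=0$, and
$\|\na v_2\|_{L^1(Q_{1/4})}\le C\|b\|_{L^1(Q_{1/2})}$ if $F=0$.

We apply this first with $v=n$, $b=0$, and $F=n(S\na c+u)$. We apply it a second time with
$v=c-\bar c$, $b=-nf-u\cdot\na c$, and $F=0$; here
$\|b\|_{L^1(Q_{1/2})}\le C(m+\eps_1\sqrt m)$. In view of \eqref{poinc} and \eqref{flux}, we obtain
decompositions $n=n_1+n_2$ and $c-\bar c=c_1+c_2$ in $Q_{1/4}$ with
\begin{align*}
  |n_1| &\le Cm, & \|n_2\|_{L^1(Q_{1/4})} &\le C\eps_1^\sigma m, \\
  |\na c_1| &\le C\sqrt m, & \|\na c_2\|_{L^1(Q_{1/4})} &\le C\eps_1^\sigma\sqrt m.
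\end{align*}

{\em Step 3: Choice of the constants.} Let $\Sigma$ be the subset of $Q_{1/4}$ where
$c<\delta/2$, or $|n_2|>m$, or $|\na c_2|>\sqrt m$. Chebyshev's inequality and \eqref{poinc} give
$|\Sigma|\le C\eps_1^\sigma/\delta$. In $Q_{1/4}\setminus\Sigma$, we have $n+\Gamma\le Cm/\delta$.
By \eqref{small},
$$
  E(z,\theta r) = \theta^{-d}\int_{Q_\theta}(n+\Gamma)dxdt
  \le C\bigg(\frac{\theta^2}{\delta}
  + \theta^{-d}\Big(\frac{\eps_1^\sigma}{\delta}\Big)^{2/(d+2)}\bigg)m.
$$
We choose first $\theta$ and then $\eps_1$ so small that the right-hand side is at most $m/4$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\subsection{Continuity and $L^p$ bounds}

We return to the original variables. The last lemma adapts the functional of
\cite{Tao11}, so that $c$ only has to be close to a fixed smooth profile rather than small.

\begin{lemma}\label{lem.Lp}
For every $p\ge 2$, there exist $\delta_p>0$, $C_p>0$, and a smooth function
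$\phi:[-\delta_p,\delta_p]\to[1,2]$ with the following property. Let
$c_*\in C^2(\overline\Omega)$ satisfy $\na c_*\cdot\nu=0$ on $\pa\Omega$. On every time interval
where $|c-c_*|\le\delta_p$ in $\Omega$,
$$
  \frac{d}{dt}\int_\Omega n^p\phi(c-c_*)dx + \int_\Omega|\na n^{p/2}|^2dx
  \le C_p\int_\Omega n^p\big(|\na c_*|^2+|\Delta c_*|+|u||\na c_*|\big)dx.
$$
\end{lemma}

\begin{proof}
For $\mu\ge 1$, let $\delta_p=1/(4\mu)$ and $\phi(\xi)=1+\mu(\xi+\delta_p)^2$. Then
$1\le\phi\le 2$, $0\le\phi'\le 1$, and $\phi''=2\mu$ on $[-\delta_p,\delta_p]$.
With $\xi=c-c_*$ and $\phi=\phi(\xi)$,
\begin{align*}
  \frac{d}{dt}\int_\Omega n^p\phi\,dx
  &= -\int_\Omega\na(pn^{p-1}\phi)\cdot(\na n-nS\na c)dx
  - \kappa\int_\Omega\na(n^p\phi')\cdot\na\xi\,dx \\
  &\phantom{xx}{}+ \int_\Omega n^p\phi'\big(\kappa\Delta c_*-u\cdot\na c_*-nf\big)dx.
\end{align*}
The term containing $nf$ is nonpositive. Set $\psi=n^{p/2}$. Since $4(p-1)/p\ge 2$,
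the combined integrand of the first line is at most
\begin{align*}
  -2|\na\psi|^2 &- 2\kappa\mu\psi^2|\na\xi|^2
  + C\big(\psi|\na\psi|+\psi^2|\na\xi|\big)\big(|\na\xi|+|\na c_*|\big) \\
  &\le -|\na\psi|^2 - (2\kappa\mu-C')\psi^2|\na\xi|^2 + C'\psi^2|\na c_*|^2,
\end{align*}
where $C$ and $C'$ depend on $p$, $\kappa$, and $S$, but not on $\mu$. It remains to choose
$\mu\ge C'/(2\kappa)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.main}]
{\em Step 1: Continuity of $c$.} Let $z_0=(x_0,T)$ and $a=\limsup_{z\to z_0}c(z)$. We claim
that $c(z)\to a$ as $z\to z_0$. This is clear if $a=0$. Let $a>0$ and $\delta=\min\{1,a/2\}$.
For $z\in Q_r(z_0)$, we have $Q_r(z)\subset Q_{2r}(z_0)$. By Lemmas \ref{lem.W} and
\ref{lem.zero} and (F3),
\begin{equation}\label{unif}
  \sup_{z\in Q_r(z_0)}\Big(E(z,r)+|\bar c(z,r)-a|+\|u\|_{L^{d+2}(Q_r(z))}\Big)\to 0
  \quad\mbox{as }r\to 0.
\end{equation}
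For small $r$ and all such $z$, the hypotheses of Lemma \ref{lem.decay} hold, and
$\bar c(z,r)-2C_\delta E(z,r)^{1/2}\ge\delta$. By induction, that lemma applies
at all radii $\theta^jr$ and gives
$$
  E(z,\theta^jr)\le 4^{-j}E(z,r), \quad
  |\bar c(z,\theta^jr)-\bar c(z,r)| \le 2C_\delta E(z,r)^{1/2}.
$$
As $c$ is continuous at $z$, the limit $j\to\infty$ yields
$|c(z)-\bar c(z,r)|\le 2C_\delta E(z,r)^{1/2}$. The claim follows from \eqref{unif}.

Thus $c$ has a limit at every point of $\overline\Omega\times\{T\}$. These limits define a
continuous extension of $c$ to the compact set $\overline\Omega\times[0,T]$.

{\em Step 2: Bounds for $n$.} Let $p\ge 2$. By uniform continuity, there is $t_*<T$ such that
$|c-c_*|\le\delta_p$ in $\Omega\times[t_*,T)$, where $c_*=c(\cdot,t_*)$.
For $\psi=n^{p/2}$, the H\"older and Gagliardo-Nirenberg inequalities give
$$
  \int_\Omega|u|\psi^2dx \le \|u\|_{L^{d+2}(\Omega)}\|\psi\|_{L^{2q_1}(\Omega)}^2
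  \le C\|u\|_{L^{d+2}(\Omega)}\|\psi\|_{L^2(\Omega)}\|\psi\|_{H^1(\Omega)}.
$$
By Lemma \ref{lem.Lp} and Young's inequality, $y=\int_\Omega n^p\phi(c-c_*)dx$ satisfies
$$
  y' \le C\big(1+\|u\|_{L^{d+2}(\Omega)}^2\big)y\quad\mbox{in }(t_*,T),
$$
where $C$ now also depends on $p$ and $c_*$. The coefficient is integrable in time, so $y$ is
bounded by Gronwall's lemma.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Analysis for the two models}\label{sec.two}

In this section, constants may also depend on the data, but not on time.
Let $\mathcal L$ be the Stokes operator in $L^2(\Omega)$ and $\mathbb P$ the Helmholtz projection.
We work in the space
$$
  \mathcal X = C^0(\overline\Omega)\times W^{1,2d}(\Omega)\times D(\mathcal L^{7/8}).
$$
For $d=3$, the last factor embeds into $L^\infty(\Omega)$. In the first model, this
factor and all terms containing $u$ are omitted. The initial data are supposed to satisfy
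\begin{equation}\label{data}
  (n_I,c_I,u_I)\in\mathcal X, \quad n_I\ge 0,\ c_I\ge 0, \quad n_I\not\equiv 0,\ c_I\not\equiv 0.
\end{equation}

\subsection{Existence of solutions}

\begin{theorem}\label{thm.ex}
Assume \eqref{hyp.f}, \eqref{hyp.S}, and \eqref{data}. Then the first model in any
dimension $d\ge 2$, and the second model in dimension $d=3$, have a unique global classical
solution
$$
  (n,c,u)\in C^0([0,\infty);\mathcal X)\cap C^\infty(\overline\Omega\times(0,\infty)).
$$
The functions $n$ and $c$ are positive for $t>0$.
\end{theorem}

The proof needs a continuation criterion and a global entropy estimate. Both are of a
known type \cite{TaWi12,Win12}; we include the arguments for the present setting.

\begin{lemma}\label{lem.loc}
Each model has a unique maximal solution in $C^0([0,T^*);\mathcal X)$, where
$0<T^*\le\infty$. It is smooth with $n,c>0$ for $t>0$. If $n$ is bounded in
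$L^{4d}(\Omega)$ on $[0,T^*)$, then $T^*=\infty$ and $(n,c,u)$ is bounded in $\mathcal X$.
\end{lemma}

\begin{proof}
We use the mild formulation
\begin{align*}
  n(t) &= e^{t\Delta}n_I - \int_0^te^{(t-s)\Delta}\diver(nS\na c+nu)ds, \\
  c(t) &= e^{\kappa t\Delta}c_I - \int_0^te^{\kappa(t-s)\Delta}(nf(c)+u\cdot\na c)ds, \\
  u(t) &= e^{-t\mathcal L}u_I + \int_0^te^{-(t-s)\mathcal L}\mathbb P(n\na\Phi)ds.
\end{align*}
By (F4), for $0<t\le 1$ and $1\le p\le\infty$,
$$
  \|e^{t\Delta}\diver F\|_{L^\infty}\le Ct^{-3/4}\|F\|_{L^{2d}}, \quad
  \|\na e^{\kappa t\Delta}v\|_{L^p}\le Ct^{-1/2}\|v\|_{L^p}.
$$
In addition, $\|\mathcal L^{7/8}e^{-t\mathcal L}\|\le Ct^{-7/8}e^{-\alpha t}$ for all $t>0$ and some
$\alpha>0$. The contraction argument of \cite[Lemma 2.1]{Win12} therefore applies; the matrix
$S$ enters only through its $L^\infty$ norm. It gives a unique maximal solution, whose norm in
$\mathcal X$ is unbounded if $T^*<\infty$. Since the boundary conditions reduce to \eqref{bic},
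smoothness for $t>0$ follows from linear parabolic and Stokes regularity. Positivity follows from the
strong maximum principle.

Now let $n$ be bounded in $L^{4d}(\Omega)$. The third equation shows that $u$ is bounded in
$D(\mathcal L^{7/8})$, and thus in $L^\infty(\Omega)$. We apply the second equation on
$(t-\tau,t)$ with $\tau\le 1$. Then $y(t)=\|\na c(t)\|_{L^{4d}}$ satisfies
$$
  y(t) \le C\tau^{-1/2} + C\tau^{1/2}\Big(1+\sup_{(t-\tau,t)}y\Big).
$$
Taking $\tau$ small, we see that $y$ is bounded on $[t_0,T^*)$ for any $t_0>0$.
Hence $nS\na c+nu$ is bounded in $L^{2d}(\Omega)$ there. The first equation, again on
$(t-\tau,t)$, bounds $n$ in $L^\infty(\Omega)$.
\end{proof}

After a shift in time, the maximal solution is a regular solution on $[0,T^*)$.
We make this shift from now on.

\begin{lemma}\label{lem.glob}
There is $C>0$ such that $\int_J\int_\Omega n^q\,dxdt\le C$ for every interval
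$J\subset[0,T^*)$ of length at most one.
\end{lemma}

\begin{proof}
Set $\mathbf D=\int_\Omega\D\,dx$. By (F1), \eqref{elem}, and mass conservation,
$$
  \int_\Omega(n^q+\Gamma^2)dx \le C(1+\mathbf D).
$$
We apply Lemma \ref{lem.ent} with $\zeta\equiv 1$ and $m=1$. Since $K_1\le\eps n^q+C_\eps$ for all
$\eps>0$, the Young and Poincar\'e inequalities lead to
$$
  \frac{d}{dt}\int_\Omega(h_1+g)dx + \frac\gamma2\mathbf D \le C_1\big(1+\|\na u\|_{L^2}^2\big).
$$
In the second model, we test \eqref{eq.u} with $u$ and use the Gagliardo-Nirenberg inequality:
$$
  \frac{d}{dt}\|u\|_{L^2}^2+\|\na u\|_{L^2}^2 \le C\|n\|_{L^{6/5}}^2
  \le C\|\sqrt n\|_{L^2}^3\|\sqrt n\|_{H^1} \le C(1+\mathbf D)^{1/2}.
$$
Thus, in both models, $\mathcal E=\int_\Omega(h_1+g)dx+(C_1+1)\|u\|_{L^2}^2$ satisfies
$$
  \mathcal E' + \frac\gamma4\mathbf D + \|\na u\|_{L^2}^2 \le C, \qquad
  0\le\mathcal E\le C\big(1+\mathbf D+\|\na u\|_{L^2}^2\big).
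$$
Hence $\mathcal E$ is bounded on $[0,T^*)$ and $\int_J\mathbf D\,dt\le C$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.ex}]
Suppose that $T:=T^*<\infty$. We claim that $u\in L^{d+2}(\Omega_T)$. This is trivial in the
first model. In the second model, Lemma \ref{lem.glob} gives $n\in L^{5/3}(\Omega_T)$.
By maximal regularity for the Stokes system \cite{GiSo91}, $u$, $\pa_tu$, and $\na^2u$
belong to $L^{5/3}(\Omega_T)$. For $d=3$, the parabolic Sobolev embedding
$W^{2,1}_{5/3}(\Omega_T)\hookrightarrow L^5(\Omega_T)$ holds
\cite[Chapter II, Lemma 3.3]{LSU68}, which proves the claim.
By Theorem \ref{thm.main}, $n$ is bounded in $L^{4d}(\Omega)$ on $[0,T)$. This contradicts
Lemma \ref{lem.loc}.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\subsection{Long-time behavior of the solutions}

Let $\hat n$ be the mean value of $n_I$.

\begin{theorem}\label{thm.long}
The solution from Theorem \ref{thm.ex} is bounded in $\mathcal X$ uniformly in time.
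In particular, $n\in L^\infty(\Omega\times(0,\infty))$. As $t\to\infty$,
$$
  \|n(t)-\hat n\|_{L^2(\Omega)} + \|c(t)\|_{L^\infty(\Omega)} + \|u(t)\|_{L^2(\Omega)} \to 0.
$$
\end{theorem}

\begin{proof}
Integrating \eqref{eq.W} and using $0\le W\le 1$, we find that
\begin{equation}\label{Gint}
  \int_0^\infty\int_\Omega\big(|\na c|^2+ncf(c)\big)dxdt < \infty.
\end{equation}
The mean value of $c(t)$ decreases to some $c_\infty\ge 0$. By \eqref{Gint}, the Poincar\'e
inequality, and the bound $c\le M$, the norm of $c-c_\infty$ in $L^p(\Omega\times(t,t+1))$
tends to zero as $t\to\infty$, for every $p<\infty$. Together with Lemma \ref{lem.glob}
and \eqref{Gint}, this gives
$$
  |\Omega|\,\hat n\,c_\infty f(c_\infty)
  = \lim_{t\to\infty}\int_t^{t+1}\int_\Omega ncf(c)\,dxds = 0.
$$
Hence $c_\infty=0$. We repeat the proof of Lemma \ref{lem.trunc} with $k=1$ on the whole of
$\Omega$, using cutoffs that depend on time only. The drift term then vanishes, and we obtain
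$\|c(t+1)\|_{L^\infty(\Omega)}^2\le C\|c^2\|_{L^2(\Omega\times(t,t+1))}\to 0$.

For large $t$, Lemma \ref{lem.Lp} therefore applies with $c_*=0$ and $p=4d$. It shows that
$\int_\Omega n^{4d}\phi(c)dx$ is eventually nonincreasing. By Lemma \ref{lem.loc}, the solution is
bounded in $\mathcal X$.

Finally, we test \eqref{eq.n} with $n-\hat n$ and \eqref{eq.u} with $u$. Since $n$ is bounded and
$\int_\Omega u\cdot\na\Phi\,dx=0$,
$$
  \frac{d}{dt}\|n-\hat n\|_{L^2}^2+\|\na n\|_{L^2}^2 \le C\|\na c\|_{L^2}^2, \quad
  \frac{d}{dt}\|u\|_{L^2}^2+\|\na u\|_{L^2}^2 \le C\|n-\hat n\|_{L^2}^2.
$$
The Poincar\'e inequality and \eqref{Gint} imply the convergence of $n$, and then that of $u$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\end{document}
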